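\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{problem}[theorem]{Problem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbf P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\bj}{\bar\jmath}
\newcommand{\hull}[1]{\langle #1\rangle}

\begin{document}
\title[The threshold for $k$-cross bootstrap percolation]{On the second and third terms of the Holroyd--Liggett--Romik threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction and statement of results}

Fix an integer $k\ge2$. In the \emph{$k$-cross model} of Holroyd, Liggett, and Romik \cite{HLR}, the neighbours of $y\in\Z^2$ are the sites
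\[y\pm(d,0),\qquad y\pm(0,d)\qquad(1\le d<k).\]
At time $0$ a random set $A$ is infected, which contains each site independently with probability $p$. At each step, every site with at least $k$ infected neighbours becomes infected forever. Let $\tau$ be the time at which the origin is infected. Let $\mathcal P(N,p)$ be the probability that the sites of $A$ in an $N\times N$ square eventually infect that square. The model has the following sharp threshold.

\begin{theorem}[Holroyd, Liggett, and Romik \cite{HLR}]\label{thm:HLR}
Let $\lambda_k:=\frac{\pi^2}{3k(k+1)}$. As $p\to0$ and $N\to\infty$, we have $\mathcal P(N,p)\to1$ if $\liminf p\log N>\lambda_k$, and $\mathcal P(N,p)\to0$ if $\limsup p\log N<\lambda_k$.
\end{theorem}

The case $k=2$ is two-neighbour bootstrap percolation, for which Theorem \ref{thm:HLR} is due to Holroyd \cite{Ho}. There the convergence to the threshold is known to be slow. Gravner and Holroyd \cite{GH} showed that the critical value of $\log N$ is at most $\lambda_2/p-c/\sqrt p$. Gravner, Holroyd, and Morris \cite{GHM} matched the second term up to logarithms, and Hartarsky and Morris \cite{HM} up to a constant. Hartarsky and Teixeira \cite{HT} found the exact constant for the Frob\"ose variant, and a corresponding explicit bound for $k=2$. The modified model was recently treated by Hartarsky, Maura, and Teixeira \cite{HMT}.

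All of these refinements concern nearest-neighbour rules. For rules of longer range, first-order thresholds are known in considerable generality \cite{DH}. For $k\ge3$, Bringmann and Mahlburg \cite{BM} studied local models, in which infection spreads from a single centre. They located the second term between $cp^{-1/2}$ and $p^{-1/2}$ times a power of $\log(1/p)$. Local growth bounds the true threshold from one side only, and to our knowledge the error on the other side has remained $o(1/p)$. This leaves the following question.

\begin{problem}\label{prob}
For $k\ge3$, find the order and the constant of the correction to the threshold in Theorem \ref{thm:HLR}.
\end{problem}

We solve Problem \ref{prob} and also determine the next term. For $\theta>0$ write $[d]:=1+\theta+\dots+\theta^{d-1}$ and
\[
P:=\sum_{i=0}^{k-1}(i+1)\theta^i,\qquad Q:=\sum_{d=1}^k[d],\qquad H:=PQ+\theta^k\left(2Q-2[k]-1\right).
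\]
Define functions $g$ and $h$ on $(0,\infty)$ parametrically by
\begin{equation}\label{eq:param}
z=\log\frac{[k+1]}{\theta[k]},\qquad g(z):=\log\frac{[k+1]}{[k]},\qquad h(z):=\frac{\sqrt{(2+\sqrt2)\,\theta^kH}}{P}.
\end{equation}
The function $g$ is that of \cite{HLR}, where it is shown that $\int_0^\infty g=\lambda_k$. Set
\begin{gather*}
\mu_k:=\int_0^\infty h(z)\,dz=\sqrt{2+\sqrt2}\int_0^\infty\frac{\theta^{\frac k2-1}\sqrt H}{[k][k+1]}\,d\theta,\qquad
\nu_k:=\int_0^\infty\sqrt{\frac{g''(z)}{8h(z)}}\,dz,\\
F(p):=\frac{\lambda_k}{p}-\frac{\mu_k}{p^{1/2}}+\frac{\nu_k}{p^{1/4}}.
\end{gather*}

\begin{theorem}\label{thm:main}
For every $k\ge3$ there is a constant $C_k$ such that, with $r(p):=C_kp^{-1/8}\log^4(1/p)$, we have, as $p\to0$,
\[\P\big(|\log\tau-F(p)|\le r(p)\big)\to1.\]
Moreover, $\mathcal P(N,p)\to0$ if $\log N\le F(p)-r(p)$, and $\mathcal P(N,p)\to1$ if $\log N\ge F(p)+r(p)$. Consequently, the solution $p_c(N)$ of $\mathcal P(N,p)=\frac12$ satisfies
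\[
p_c(N)=\frac{\lambda_k}{\log N}-\frac{\mu_k\lambda_k^{1/2}}{(\log N)^{3/2}}+\frac{\nu_k\lambda_k^{3/4}}{(\log N)^{7/4}}+O\left(\frac{(\log\log N)^4}{(\log N)^{15/8}}\right).
\]
\end{theorem}

\begin{remark}
Numerically, $\mu_3\approx2.52$. The logarithm of the probability of a critical droplet is $-2F(p)+O(r(p))$, so its coefficients are twice those of $F$. For comparison with the two-neighbour literature, the formula above gives $2\mu_2\approx7.0545$.
\end{remark}

We explore a growing rectangle while recording which of its sides are blocked. This device, and the four-state eigenvalue problem that produces $\sqrt{2+\sqrt2}$, are due to Hartarsky and Teixeira \cite{HT}. The merging process goes back to Aizenman and Lebowitz \cite{AL}, and its use with disjoint occurrence to Holroyd \cite{Ho}. We add two ingredients. The first is an explicit potential on rectangles which is strictly subadditive. It controls all non-local growth within one induction. The second is an approximate eigenfunction of the exploration, Gaussian in the difference of the side lengths. Adding or subtracting a small constant turns it into a supersolution or a subsolution, so that one computation yields both bounds.

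Section \ref{sec:notation} collects estimates for $g$ and $h$ and the deterministic facts about the model. Section \ref{sec:potential} introduces the potential, and Section \ref{sec:exploration} the exploration and its approximate eigenfunction. In Section \ref{sec:droplet} we estimate the probability of a critical droplet and deduce Theorem \ref{thm:main}.

\section{Notation and Preliminary Results}\label{sec:notation}

From now on $p$ is sufficiently small. The positive constants $c,C$ and all implied constants depend only on $k$. We use the standard inequalities of Harris \cite{Ha} and of van den Berg and Kesten \cite{BK}: increasing events are positively correlated, and the probability that they occur disjointly is at most the product of their probabilities. Put
\[s:=-\log(1-p),\qquad L:=\log(1/p),\qquad \xi:=\sqrt{2+\sqrt2}.\]

With $x:=e^{-z}$ and $f:=e^{-g(z)}$, \eqref{eq:param} gives $x=\theta f$ and $(1-x)/f=1/[k]$. Hence
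\begin{equation}\label{eq:pi}
\pi_j:=(1-x)x^{j-1}f^{-j}=\frac{\theta^{j-1}}{[k]}\qquad(1\le j\le k)
\end{equation}
is a probability vector, with mean $\bj:=P/[k]$. We regard all these quantities as functions of a length $m>0$ through $z=sm$. Thus $x(m)$ is the probability that $m$ given sites are \emph{empty}, that is, not in $A$. Define
\begin{gather*}
G(m):=g(sm),\quad \kappa:=\sqrt s\,h(sm),\quad u:=x^k,\quad v:=\frac{sH}{f^k[k]^2},\quad \epsilon:=\sqrt{\frac vu},\\
\gamma:=\sqrt{2\kappa G''},\qquad \ell:=\frac1{4\kappa},\qquad E:=\gamma\ell.
\end{gather*}
Note that
\begin{equation}\label{eq:uv}
\xi\sqrt{uv}=\bj\kappa.
\end{equation}
Orders of magnitude are expressed through
\[D:=\min(m,1/s),\qquad M:=De^{-ksm}\le D,\qquad \omega:=M^{1/8}/D.\]

\begin{lemma}\label{lem:orders}
The function $G$ is decreasing and convex. Uniformly for $m>0$,
\begin{gather*}
f^k\asymp1-x\asymp sD,\quad |G'|\asymp\frac M{D^2},\quad G''\asymp\frac M{D^3},\quad u=\frac MD,\quad v\asymp\frac1D,\\
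\epsilon\asymp M^{-1/2},\qquad \kappa\asymp\frac{M^{1/2}}D,\qquad \gamma\asymp\frac{M^{3/4}}{D^2},\qquad E\asymp\frac{M^{1/4}}D.
\end{gather*}
The functions estimated here, as well as $\pi_j$ and $\bj$, have logarithmic derivative $O(1/D)$.
\end{lemma}

\begin{proof}
We have $dz/d\theta=-P/(\theta[k][k+1])$ and $[k][k+1]=P+\theta^kQ$. Since $g-z=\log\theta$, it follows that
\[
g'=-\frac{\theta^kQ}P,\qquad \frac d{dz}=-(1+|g'|)\,\theta\frac d{d\theta},\qquad
\frac{g''}{|g'|(1+|g'|)}=k+\theta\frac d{d\theta}\log\frac QP.
\]
The last expression lies in $[1,2k-1]$, because $P$ and $Q$ have degree $k-1$ and positive coefficients. The polynomial $H$ has degree $2k-2$ and positive coefficients. Considering $\theta\to0$ and $\theta\to\infty$, we obtain
\[
|g'|\asymp h^2\asymp\theta^k\asymp\frac{e^{-kz}}{\min(z,1)},\qquad f^k\asymp1-x\asymp\frac1{1+|g'|}\asymp\min(z,1).
\]
This gives the stated orders. Each function in question is a product of powers of rational functions of $\theta$ that are positive on $(0,\infty)$. For such functions $\theta\frac d{d\theta}\log$ is bounded, which proves the last claim.
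\end{proof}

We mainly work between the scales
\[m_0:=\lceil p^{-1/20}\rceil\qquad\text{and}\qquad\Lambda:=\frac{19L}{20ks}.\]
For $m_0\le m\le\Lambda+1/s$ we have $M\ge cp^{-1/20}$, so powers of $L$ are negligible against powers of $M$. Lemma \ref{lem:orders} also gives
\begin{gather}
\int_0^m(\kappa+E)=O\big(D(m)^{1/2}\big),\qquad \sum_{m'\in\frac12\Z,\ 1\le m'\le m}\omega(m')=O\big(D(m)^{1/8}\big),\label{eq:sums}\\
\int_0^m(G-\kappa+E)=F(p)+O\big(p^{-1/20}\big)\qquad(m\ge\Lambda).\label{eq:F}
\end{gather}

We turn to the geometry. For $X\subset\Z^2$, the \emph{closure} $\overline X$ is the set eventually infected by $X$, and the \emph{hull} $\hull X$ is the smallest rectangle containing $X$. Rectangles are closed. Connectedness refers to the neighbour relation of the model. If a rectangle $S$ has $a$ columns and $b$ rows, set
\[m(S):=\frac{a+b}2,\qquad \delta(S):=\frac{a-b}2,\qquad \phi(S):=a+b+k-2.\]
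We call $m(S)$ the \emph{size} of $S$.

The \emph{lines} of a side of $S$ are its outward translates by $1,2,\dots$, and its \emph{buffer} is the union of the first $k$ lines. If the top right site of $S$ is the origin, the \emph{corner set} between the top and right sides is
\[\{(1,d),(d,1):1\le d<k\}.\]
The other three corner sets are defined by symmetry. For a set $J$ of sides, let $B(S,J)$ be the union of the buffers of the sides in $J$ and of the corner sets between two sides in $J$. The set of all four sides is denoted by $\square$.

If $y\in B(S,J)$, then $\hull{S\cup\{y\}}$ arises from $S$ by moving one side in $J$ (for a buffer) or two (for a corner set), by at most $k$ lines in total. Furthermore,
\begin{equation}\label{eq:grow}
\overline{S\cup\{y\}}=\hull{S\cup\{y\}}\qquad\text{if } a,b\ge k\text{ and }y\in B(S,\square).
\end{equation}
Indeed, every site of a first line has $k-1$ neighbours in $S$. Such a line therefore fills once it contains $y$ or a neighbour of $y$, and one iterates.

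We say that sets $U_1,\dots,U_r$ are \emph{linked at} a site $y_0$ if $k$ distinct neighbours of $y_0$ can be distributed among them so that each set receives at least one, and contains those it receives. In that case
\begin{equation}\label{eq:phi}
\operatorname{dist}(y_0,\hull{U_i})<k,\qquad \phi\big(\hull{U_1\cup\dots\cup U_r}\big)\le\sum_i\phi(\hull{U_i}),
\end{equation}
where distances are in $\ell^1$. To see this, suppose that $U_i$ receives $n_i$ neighbours. A rectangle not containing $y_0$ meets at most one arm of the cross at $y_0$, so $\operatorname{dist}(y_0,\hull{U_i})\le k-n_i$. The function $\phi-k$ is subadditive for the hull of rectangles with a common site. Applying this to the rectangles $\hull{U_i\cup\{y_0\}}$ and using $\sum n_i=k$ gives \eqref{eq:phi}.

\emph{Clusters} are defined recursively. A single site is a cluster. A union of at least two disjoint clusters whose closures are linked at some site is a cluster, and those clusters are its \emph{children}. By induction, a cluster $X$ has connected closure and satisfies
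\begin{equation}\label{eq:count}
\phi(\hull X)\le k|X|.
\end{equation}
The closure of any finite set is a union of closures of clusters contained in it: start from single sites, and merge as long as the union of the closures is not closed. We write
\[I(R):=\P\big(R\text{ is the hull of a cluster contained in }A\big).\]

A \emph{helper} for a rectangle $S$ is a family of $r$ disjoint clusters $X_1,\dots,X_r$, with $1\le r<k$, such that the $X_i$ are disjoint from $S$, their hulls $T_i$ have size at most $m(S)$, and $S,\overline{X_1},\dots,\overline{X_r}$ are linked at some site.

\begin{lemma}\label{lem:seed}
Let $X$ be a cluster with hull $R$, and let $k^2\le m\le m(R)$. Then $X$ contains a cluster whose hull $S_0$ has size in $[m,(k+1)m]$, such that every rectangle $S$ with $S_0\subset S\subsetneq R$ has a helper contained in $X$.
\end{lemma}

\begin{proof}
Descend from $X$, always passing to a child whose hull has the largest size. Let $S_0$ be the last hull on this path of size at least $m$. By \eqref{eq:phi} its size is at most $km+k^2$.

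Given $S$, let $X'$ be the last cluster on the path which is not contained in $S$. Its largest child lies in $S$, so the hulls of all its proper descendants have size at most $m(S)$. Among $X'$ and its descendants, choose a minimal one meeting both $S$ and its complement. Each of its children is contained in $S$ or disjoint from $S$, and both kinds occur. Those of the first kind have their closures in $S$, so those of the second kind form a helper.
\end{proof}

\begin{lemma}\label{lem:corner}
Suppose that a helper for $S$ has no site in $B(S,\square)$, and put $n:=\max(2,\lceil\frac1k\sum_i\phi(T_i)\rceil)$. Then it has at least $n$ sites, and it lies within distance $Cn$ of one corner of $S$.
\end{lemma}

\begin{proof}
Let $y_0$ be the linking site. If the helper is a single site $y$, then $y_0$ has $k-1$ neighbours in $S$, and so lies in $S$ or in a first line. Its neighbour $y\notin S$ then lies in $B(S,\square)$, which is excluded. Together with \eqref{eq:count}, this proves the first claim.

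Take a square $\Gamma$ of side $O(n)$ which meets $S$ and contains all $T_i$. Suppose that it contains no corner of $S$. Then, up to symmetry, every row of $\Gamma$ meets $S$. The two infinite vertical strips of width $k$ through the left and right buffers thus contain no site of $S$ or of the helper. A site of such a strip has only $k-1$ neighbours outside it, so the complement of the two strips is closed. Hence the connected set $S\cup\{y_0\}\cup\bigcup_i\overline{X_i}$ avoids both strips, and therefore lies between them. This forces the helper into $S$, a contradiction.
\end{proof}

\section{The Potential}\label{sec:potential}

In this section we define a function of the dimensions of a rectangle which accounts for the leading cost of its growth. For $|\delta|\le m$ let
\[\Phi(m,\delta):=2\int_0^mG(w)\,dw+\delta^2|G'(m)|,\qquad \Phi(S):=\Phi(m(S),\delta(S)).\]
Give the left and right sides the \emph{sign} $\rho=1$, and the other two the sign $\rho=-1$. A side of sign $\rho$ has length $b=m-\rho\delta$, and moving it by $j$ lines adds $(j/2,\rho j/2)$ to $(m,\delta)$. The rate of change of $\Phi$ per line is
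\begin{equation}\label{eq:tilt}
\partial_\rho\Phi=G(m)-\rho\delta G'(m)-\tfrac12\delta^2G''(m)=G(b)-\Delta,
\end{equation}
where $\Delta:=\beta(b,m)+\frac12\delta^2G''(m)\ge0$ and
\[\beta(b,m):=G(b)-G(m)-(b-m)G'(m)=\int_b^m(w-b)G''(w)\,dw.\]
Functions written without an argument are evaluated at $m$.

\begin{lemma}\label{lem:tilt}
We have $\partial_\rho\Phi=G+O(\min(1,|\delta|/D))$, and the second derivatives of $\Phi$ are $O(1/D)$. If $|\delta|\le D/2$, then $\Delta=\delta^2G''(1+O(|\delta|/D))$. If $|\delta|\ge D/2$, then $\Delta\ge c(u(b)+u(m))$.
\end{lemma}

\begin{proof}
Since $|\delta|/D\le\max(1,sm)$ and $M/D=e^{-ksm}$, all but the last claim follow from Lemma \ref{lem:orders} and Taylor's formula. If $|\delta|\ge D/2$, then $\delta^2G''\ge c\,u(m)$, which suffices for $b\ge m$. If $b\le m-D/2$, then $G''\ge c\,u(b)/D^2$ on $[b+D/4,b+D/2]$, so that $\beta(b,m)\ge c\,u(b)$.
\end{proof}

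To start our induction we lower $\Phi$ at small scales. Let $m_1$ be a large constant multiple of $m_0$, let $\eta>0$ be a small constant, and put
\[K(m):=\eta\int_0^m\max\left(0,\log\frac{m_1}w\right)dw,\qquad \Theta(S):=\Phi(S)-K(m(S)).\]
Thus $K=O(m_0)$, and $K'(m)=O(1)$ for $m\ge m_0$. The next two lemmas fix $\eta$ and $m_1$, in this order.

\begin{lemma}\label{lem:subadd}
One can choose $\eta$, independently of $m_1/m_0$, so that the following holds. Let $S,T$ be rectangles of sizes $m\ge m_0$ and $n\le m$. Suppose that each dimension of $S'$ exceeds that of $S$ by an amount between $0$ and the corresponding dimension of $T$. Then
\[\Theta(S')\le\Theta(S)+\Theta(T)-\eta\min(n,D(m)).\]
\end{lemma}

\begin{proof}
Write $\delta=\delta(S)$, $\zeta=\delta(T)$, $m(S')=m+n'$ and $\delta(S')=\delta+\zeta'$. Then $|\zeta'|\le n'$ and $|\zeta'-\zeta|\le n-n'$, so
\[(\delta+\zeta')^2\le\delta^2+\zeta^2+2mn'+2n'(n-n').\]
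Put $\alpha:=|G'(m+n')|$. Since $\alpha\le|G'(m)|\le|G'(n)|$, the difference $\Phi(S)+\Phi(T)-\Phi(S')$ is at least
\[2\int_0^{n'}\big(G(w)-G(w+m)-\alpha m\big)\,dw+2\int_{n'}^n\big(G(w)-\alpha n'\big)\,dw.\]
The first integrand equals $\int_w^{w+m}(|G'|-\alpha)\ge\int_w^m(|G'|-|G'(m)|)=\beta(w,m)$. By convexity $\alpha n'\le G(m)-G(m+n')$, so the second is at least $\beta(w,m)+G(2m)$.

Lemma \ref{lem:orders} gives $\beta(w,m)\ge c\log(D/w)$ for $w\le D/2$. Hence, with $W:=\int_0^{\min(n,D)}\log(2D/w)\,dw$ and $\eta$ small enough,
\[\Phi(S)+\Phi(T)-\Phi(S')\ge2\eta W+2(n-n')G(2m).\]
For $w\le m$ we have $K'(w)\le\eta\log(2D/w)\mathbf 1_{w\le D}+K'(2m)$, and therefore
\[K(m)+K(n)-K(m+n')\le\eta W+(n-n')K'(2m).\]
Finally $K'(2m)\le G(2m)$ for small $p$, and $W\ge\min(n,D)$.
\end{proof}

\begin{lemma}\label{lem:crude}
A rectangle $R$ of size $m$ satisfies $I(R)\le(ekpm/2)^{2m/k}$. If $m_1/m_0$ is a sufficiently large constant, then $I(R)\le e^{-\Theta(R)}$ whenever $m\le(k+1)m_0$.
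\end{lemma}

\begin{proof}
By \eqref{eq:count}, at least $2m/k$ of the at most $m^2$ sites of $R$ must lie in $A$. This gives the first bound. For $m\le(k+1)m_0$, Lemma \ref{lem:orders} yields $\Phi(R)\le\frac{2m}k\log\frac1{pm}+Cm$, so $I(R)\le e^{-\Phi(R)+C'm}$. It remains to note that $K(m)\ge\eta m\log(m_1/m)$.
\end{proof}

\section{The Exploration and its Approximate Eigenfunction}\label{sec:exploration}

We now reveal $A$ around a growing rectangle. A \emph{state} is a triple $(S,J,\rho)$, where $S$ is a rectangle, $J$ is a set of \emph{blocked} sides, and $\rho=\pm1$. If $J\ne\square$, we require a side outside $J$ of sign $\rho$ which, when $J\neq\emptyset$, is adjacent to a side in $J$. We fix one such side and call it \emph{active}. Every $J$ admits at least one sign. In the state $(S,J,\rho)$, the set $B(S,J)$ is known to be empty and nothing else outside $S$ has been revealed.

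To \emph{probe} a side is to reveal its first $k$ lines in order, stopping at the first one that meets $A$. If there is one, the probe succeeds and the side moves to that line. Otherwise the probe fails and the side is added to $J$. From a state with $J\ne\square$ we perform the following \emph{round}, in which $S$ and $J$ denote current values.

\begin{enumerate}
\item Probe the active side.
\item Reveal the rest of $B(S,J)$. If it is empty, stop; the outcome is \emph{straight} if the probe succeeded and \emph{up} if it failed. If it has two or more sites of $A$, stop. If it has exactly one, say $y$, replace $S$ by $\hull{S\cup\{y\}}$ and remove the one or two moved sides from $J$.
\item Probe these moved sides in turn. Stop if a probe fails, or if it succeeds within distance $k$ of the position that side had before $y$ was found.
\item Reveal the rest of $B(S,J)$. If it is empty, the outcome is \emph{down}.
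\end{enumerate}

Straight, up, and down outcomes are called \emph{principal}, and all others \emph{exceptional}. Up and down outcomes are \emph{turns}; they change $|J|$ by $1$ and $-1$, respectively. A straight outcome keeps $\rho$. A turn reverses $\rho$, except when the old $J$ is a pair of opposite sides, in which case it keeps $\rho$. A turn never produces a pair of opposite sides.

Each round moves the sides by $O(1)$ lines, and steps (2) and (4) reveal $O(1)$ sites. A principal outcome leads to a state $(S',J',\rho')$ in which the revealed sites outside $S'$ are exactly those of $B(S',J')$. For a down outcome this holds because each released side has advanced by more than $k$ lines. Its old buffer then lies in $S'$, and each revealed corner set next to it lies in $S'$ or in a buffer of $J'$. For a function $\varphi$ on states, let
\[\cT\varphi(S,J,\rho):=\sum_{\text{principal outcomes}}\P(\text{outcome})\,\varphi(S',J',\rho').\]

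Put $(c_0,c_1,c_2,c_3):=(1,\xi,1+\sqrt2,\sqrt2\,\xi)$, so that
\begin{equation}\label{eq:eigen}
c_1=\xi c_0,\qquad c_2+c_0=\xi c_1,\qquad c_3+c_1=\xi c_2,\qquad 2c_2=\xi c_3.
\end{equation}
Let $w_\square:=\epsilon^{19/4}$, let $w_J:=10\epsilon^2$ if $J$ is a pair of opposite sides, and let $w_J:=c_{|J|}\epsilon^{|J|}$ otherwise. With $m=m(S)$, define
\[\psi(S,J,\rho):=w_J\exp\left(\Phi(S)-2\int_0^m(\kappa-E)\right).\]
The \emph{weight} of a principal outcome is its probability times the ratio of the new to the old value of $\psi$.

Two bounds are used repeatedly. Since $pf^{-k}\asymp1/D$ and $f^k\asymp1-x$, Lemma \ref{lem:tilt} and \eqref{eq:tilt} show that probability times the increase factor of $e^\Phi$ is
\begin{equation}\label{eq:moves}
\begin{cases}O(1/D)&\text{for finding a given site in $A$ and moving at most $k$ lines},\\ O(1)&\text{for the success of any probe}.\end{cases}
\end{equation}

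\begin{lemma}\label{lem:weights}
Let $m_0\le m<\Lambda$ and $J\ne\square$, and let $b$ be the length of the active side.
\begin{enumerate}
\item[(i)] The straight outcome with advance $j$ has weight
\[\pi_j(b)\,e^{-j(\Delta+\kappa-E)}\big(1+O(1/D)\big).\]
\item[(ii)] The turns have total weight $O\big(\epsilon(u(b)+u(m))\big)$.
\item[(iii)] If $|\delta|\le D/2$, the turns have total weight $\bj\kappa+O(\kappa|\delta|/D+\omega)$, and a turn to $\square$ has weight $O(\omega)$. If $J$ is a pair of opposite sides, the main term is instead $\frac{2+\sqrt2}{10}\bj\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{eq:pi}, \eqref{eq:tilt}, and Lemmas \ref{lem:orders} and \ref{lem:tilt}. The up outcome has probability $u(b)(1-O(p))$. By \eqref{eq:moves}, the down outcomes have weight $O(1/(D\epsilon))=O(\epsilon u)$. This gives (ii).

For (iii), we may evaluate all line probabilities at $m$ and replace the increase factor of $e^\Phi$ by $f^{-1}$ per line. The relative error is $O((1+|\delta|)/D)$. We leave out the factors $w_J$ for the moment.

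Suppose that $y$ moves a side by $d$ lines. In step (3) that side must end $k+i$ lines from its old position, with $1\le i\le d$. The side therefore contributes
\[\sum_{i=1}^d(1-x)x^{i-1}f^{-k-i}=f^{-k}\frac{[d]}{[k]}.\]
Fix a blocked side adjacent to the active one. If the first probe advances by $j$ lines, then the buffer of the blocked side gains $j$ sites at each distance $d\le k$. If the first probe fails, then the corner set between the two sides is revealed. The sum of $[d][d']$ over the sites $(d,d')$ of a corner set is $2Q-2[k]-1$. Hence the down outcomes releasing this blocked side contribute
\[p\,\bj f^{-k}\frac Q{[k]}+p\,x^kf^{-2k}\,\frac{2Q-2[k]-1}{[k]^2}=\frac{pH}{f^k[k]^2}=v\,(1+O(p)).\]

If $J$ is not a pair of opposite sides, the number of blocked sides adjacent to the active one is $0,1,1,2$ for $|J|=0,1,2,3$. Since $u\epsilon=v/\epsilon=\sqrt{uv}$, equations \eqref{eq:eigen} and \eqref{eq:uv} give the main term $\bj\kappa$. A turn to $\square$ has weight $O(u\epsilon^{7/4})=O(\omega)$. For a pair of opposite sides the main term is $\sqrt{uv}\,(c_3+2c_1)/10$.
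\end{proof}

We next correct $\psi$ in the variable $\delta$. Put
\[t:=\delta+\rho\ell,\qquad Y:=\gamma t^2,\qquad \psi^\pm:=\psi\cdot\big(e^{-Y}\pm p\big),\]
with the exception that $\psi^-:=0$ when $J=\square$. The width of the Gaussian is $\sigma:=\gamma^{-1/2}\asymp DM^{-3/8}$, and $\ell/\sigma\asymp M^{-1/8}$. In particular, for $m_0\le m\le\Lambda+1/s$,
\begin{equation}\label{eq:central}
\psi^->0\quad\Longrightarrow\quad|\delta|\le L\sigma\le D/2.
\end{equation}

\begin{proposition}\label{prop:step}
Let $m_0\le m<\Lambda$ and $J\ne\square$. Then
\[\cT\psi^+\le(1+CL^3\omega)\,\psi^+.\]
If moreover $\psi^->0$ and $J$ is not a pair of opposite sides, then
\[\cT\psi^-\ge(1-CL^3\omega)\,\psi^-.\]
\end{proposition}

\begin{proof}
Suppose first that $|\delta|\le L\sigma$ and that $J$ is not a pair of opposite sides. Then $\Delta$, $E$ and $\gamma|t|$ are $o(\kappa)$, while $\kappa^2=O(1/D)$ and $\kappa|\delta|/D=O(L\omega)$. Since $\sum_j\pi_j(b)=1$, Lemma \ref{lem:weights} gives
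\begin{equation}\label{eq:flat}
\cT\psi=\big(1+\bj(E-\Delta)+O(L\omega)\big)\psi.
\end{equation}

Now include the factor $e^{-Y}$ in the weights. A straight advance by $j$ increases $Y$ by $\rho j\gamma t+O(L^2/D)$. The straight outcomes thus contribute
\[1-\bj\,(\Delta+\kappa-E+\rho\gamma t)+O(L^2\omega).\]
A turn replaces $t$ by $t-2\rho\ell+O(1)$, and so multiplies $e^{-Y}$ by
\[1+4\rho\gamma\ell t-4\gamma\ell^2+8\gamma^2\ell^2t^2+O\big(L^3M^{-3/8}\big).\]
As $4\kappa\ell=1$, $\gamma\ell=E$ and $\gamma^2=2\kappa G''$, the turns contribute
\[\bj\,(\kappa+\rho\gamma t-E+G''t^2)+O(L^3\omega).\]
By Lemma \ref{lem:tilt}, $G''t^2-\Delta=O\big(G''(L\sigma\ell+L^3\sigma^3/D)\big)=O(L^3\omega)$. Adding the two contributions, we find
\begin{equation}\label{eq:gauss}
\cT\big(\psi e^{-Y}\big)=\big(1+O(L^3\omega)\big)\psi e^{-Y}.
\end{equation}
Both \eqref{eq:flat} and \eqref{eq:gauss} remain true if a turn to $\square$ is omitted.

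If $\Delta\ge2E$, then $\cT\psi\le(1-E/2)\psi$. Since $L^3\omega=o(E)$, both claims follow from \eqref{eq:gauss}. If $\Delta<2E$, then $|\delta|=O(\sigma)$ and $Y=O(1)$. The terms $p\psi$ and $p\cT\psi$ are then $O(\omega\psi e^{-Y})$, and both claims again follow from \eqref{eq:gauss}.

By \eqref{eq:central}, only the bound for $\psi^+$ remains. Suppose that $|\delta|\le L\sigma$ and that $J$ is a pair of opposite sides. Then $e^{-Y}+p$ changes by a factor $1+o(\kappa)$ in a straight outcome and $1+o(1)$ in a turn. Lemma \ref{lem:weights} gives $\cT\psi^+\le(1-\bj\kappa/2)\psi^+$.

Finally, let $|\delta|>L\sigma$. Then $e^{-Y}\le p^2$ in the old and in the new state, so it suffices to show that $\cT\psi\le\psi$. If $|\delta|\le D/2$, then $\Delta=O(1)$ and
\[\cT\psi/\psi\le1-c\Delta+O(E+\kappa|\delta|/D+\omega).\]
The error is $o(\Delta)$, because $\Delta\ge c\,\delta^2M/D^3$. If $|\delta|\ge D/2$, then, as $\kappa\asymp\epsilon u$,
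\[\cT\psi/\psi\le e^{-\Delta}+O\big(\epsilon(u(b)+u(m))\big).\]
This is less than $1$ by Lemma \ref{lem:tilt}.
\end{proof}

The errors in Proposition \ref{prop:step} are absorbed by
\[\Omega(S,J):=L^4\Bigg(|J|\,\omega(m)+5\sum_{m'\in\frac12\Z,\ 1\le m'<m}\omega(m')\Bigg).\]
A principal outcome increases $m$, or keeps $m$ and increases $|J|$. It therefore increases $\Omega$ by at least $L^4\omega(m)$. By \eqref{eq:sums}, $\Omega=O(L^4D^{1/8})$.

\section{The Probability of a Critical Droplet}\label{sec:droplet}

In this section we turn Proposition \ref{prop:step} into matching bounds. The upper bound has to account for all ways in which clusters can merge.

\begin{proposition}\label{prop:upper}
Let $R$ be a rectangle with $m(R)\le(k+1)\Lambda$. Then
\[
\log I(R)\le\begin{cases}-\Theta(R)+L^5D(m(R))^{1/2}&\text{if }m(R)<\Lambda,\\ -2F(p)+Cp^{-1/8}L^4&\text{if }m(R)\ge\Lambda.\end{cases}
\]
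\end{proposition}

\begin{proof}
We use induction on $m(R)$. By Lemma \ref{lem:crude} we may assume that $m(R)>(k+1)m_0$.

For a rectangle $S\subset R$, let $\cG(S)$ be the event that every rectangle $S'$ with $S\subset S'\subsetneq R$ has a helper in $A\cap R$. This event is increasing and depends only on the sites of $R\setminus S$. Moreover $\cG(S)\subset\cG(S')$ for $S\subset S'$. Put
\begin{gather*}
V(S,J):=\P\big(\cG(S)\mid B(S,J)\text{ is empty}\big),\\
\Psi:=\psi^+e^{-K(m)-\Omega},\qquad \Psi_*(S):=\Psi(S,\emptyset,1).
\end{gather*}
Let $Z>0$ be the maximum of $V/\Psi$ over all states with $S\subset R$ and $m(S)\ge m_0$. Call such a state \emph{terminal} if $S=R$ or $m(S)\ge\Lambda$. We show that the maximum is attained at a terminal state.

For $m_0\le m\le\Lambda+1/s$, the derivatives of $Y$ are $O(\sqrt Y/\sigma+Y/D)$. Hence those of $\log(e^{-Y}+p)$ are $O(L/\sigma)$, and changing $\rho$ changes this logarithm by $O(L\ell/\sigma)=o(1)$. In this range, therefore, $\Psi\asymp w_J\Psi_*$, and $\log\Psi_*-\Phi$ changes by $O(1)$ per line. In particular \eqref{eq:moves} holds with $\Psi_*$ in place of $e^\Phi$. If $S'\supset S$ arises by adding $j$ lines, then Lemma \ref{lem:tilt} gives
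\begin{equation}\label{eq:regular}
C^{-j}\le\Psi_*(S')/\Psi_*(S)\le\big(C/f(m(S))\big)^j.
\end{equation}

\smallskip
\emph{Step 1: incomplete buffers.} Let $S\subset R$ with $m_0\le m(S)\le\Lambda+O(1)$. Suppose that $U$ contains all but $O(1)$ sites of $B(S,J)\cap R$. We claim that
\begin{equation}\label{eq:defect}
\P\big(\cG(S)\mid U\text{ is empty}\big)\le CZ\epsilon^{|J|}\Psi_*(S).
\end{equation}
The left side is at most
\[V(S,J)+p\sum_y\P\big(\cG(\hull{S\cup\{y\}})\mid U\text{ is empty}\big),\]
where $y$ runs over the missing sites. The first term is at most $CZ\epsilon^{|J|}\Psi_*(S)$ by the definition of $Z$. Each $y$ moves one or two sides in $J$, and the hypothesis holds for the new rectangle and the remaining sides. By induction on $|J|$ and \eqref{eq:moves}, its term is $O(ZD^{-1}\epsilon^{|J|-2}\Psi_*(S))$. Since $1/D=O(\epsilon^2)$, this proves \eqref{eq:defect}.

\smallskip
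\emph{Step 2: non-terminal states with $J\ne\square$.} Perform a round in the whole plane. After an exceptional stop, enlarge the rectangle to contain all sites of $A$ that were found, and unblock any side that this moves. Thus every outcome yields a pair $(S',J')$, with $B(S',J')$ known to be empty apart from $O(1)$ sites. We bound the conditional probability of $\cG(S)$ by that of $\cG(S'\cap R)$.

For exceptional outcomes we apply \eqref{eq:defect}, \eqref{eq:regular} and \eqref{eq:moves}. Relative to $Z\Psi(S,J,\rho)$, they contribute as follows.
\begin{itemize}
\item Two or more sites are found in step (2). Then $|J'|\ge|J|-2$, and the contribution is $O(D^{-2}\epsilon^{-2})$.
\item A probe fails in step (3). Then $|J'|=|J|$, and the contribution is $O(D^{-1})$.
\item A probe succeeds too early in step (3). This requires one of $O(1)$ further sites to be in $A$. Here $|J'|=|J|-1$, and the contribution is $O(D^{-2}\epsilon^{-1})$.
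\item Exactly $n\ge1$ sites are found in step (4). They lie in buffers, because the sides still blocked have not moved. Each therefore unblocks at most one side, and the contribution is $O((D\epsilon)^{-n-1})$.
\end{itemize}
All of these are $O(1/D)$.

After a principal outcome, the conditional probability of $\cG(S'\cap R)$ is at most $Z\Psi(S',J',\rho')$. If $S'\subset R$, this is the definition of $Z$. Otherwise some side $i\notin J'$ has moved beyond $R$. For $S'\cap R$, the buffer of $i$ and the corner sets next to it lie outside $R$. Hence \eqref{eq:defect} applies with $J'\cup\{i\}$, and by \eqref{eq:regular} it gives the even smaller bound $O(\epsilon Z\Psi(S',J',\rho'))$.

Proposition \ref{prop:step} now yields
\[V\le\Big(e^{-L^4\omega}(1+CL^3\omega)+O(1/D)\Big)Z\Psi<Z\Psi.\]

\smallskip
\emph{Step 3: non-terminal states with $J=\square$.} On $\cG(S)$ the rectangle $S$ has a helper in $A\cap R$, to which Lemma \ref{lem:corner} applies. Let $n$ be as in that lemma, and let $S':=\hull{S\cup\bigcup_iT_i}$. By \eqref{eq:phi}, $S'$ arises from $S$ by adding at most $kn$ lines. The event $\cG(S')$ occurs, and it is independent of the sites in $S'$. We split according to $n$, with a small constant $c_*$.

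Suppose that $n\le c_*D$. There are $O(n^4)$ choices of $S'$. The probability that $S'\setminus S$ has $n$ sites of $A$ within distance $Cn$ of a corner of $S$ is at most $(Cnp)^n$. By \eqref{eq:regular}, the range $3\le n\le c_*D$ contributes at most
\[Z\Psi_*(S)\sum_{3\le n\le c_*D}Cn^4\left(\frac{Cn}D\right)^n=O\big(ZD^{-3}\Psi_*(S)\big).\]
If $n=2$, the helper has bounded diameter while $m(S)\ge m_0$, so some side of $S$ does not move. Applying \eqref{eq:defect} to $S'$ and that side gives the contribution $O(ZD^{-2}\epsilon\Psi_*(S))$.

Suppose that $n>c_*D$, so that some $T_i$ has size at least $cD$. There are at most $p^{-C}$ choices of the $T_i$. The events involved are increasing, so we may drop the conditioning. By the inequality of van den Berg and Kesten, each choice contributes at most $Z\Psi_*(S')\prod_iI(T_i)$. Since $m(T_i)\le m(S)<\min(m(R),\Lambda)$, the induction hypothesis applies to each $T_i$. With \eqref{eq:sums}, we obtain
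\[
\frac{\Psi_*(S')}{\Psi_*(S)}\prod_iI(T_i)\le\exp\Big(\Theta(S')-\Theta(S)-\sum_i\Theta(T_i)+O\big(L^5D^{1/2}\big)\Big).
\]
Now add the $T_i$ to $S$ one at a time. Each is within distance $2k$ of $S$, so Lemma \ref{lem:subadd} applies after discarding $O(1)$ lines, which changes $\Theta$ by $O(L)$. The exponent is therefore at most $-cD$, and the whole range contributes $O(Ze^{-cD/2}\Psi_*(S))$.

Altogether $V(S,\square)=O(Z\epsilon^5\Psi_*(S))$. This is less than $Z\Psi$, because $w_\square=\epsilon^{19/4}$.

\smallskip
\emph{Step 4: conclusion.} By Steps 2 and 3, $Z$ is at most the maximum of $1/\Psi$ over terminal states. By Lemma \ref{lem:seed} and independence,
\[I(R)\le\sum_{S_0}I(S_0)V(S_0,\emptyset)\le Z\sum_{S_0}I(S_0)\Psi_*(S_0),\]
where $S_0\subset R$ has size in $[m_0,(k+1)m_0]$. For these sizes $\int_0^m(\kappa-E)\ge0$, so $I(S_0)\Psi_*(S_0)\le2$ by Lemma \ref{lem:crude}. Also $w_J(e^{-Y}+p)\ge p^C$. Hence
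\[\log I(R)\le CL+\max_{\text{terminal}}\left(-\Theta(S)+2\int_0^{m(S)}(\kappa-E)+\Omega\right).\]
If $m(R)<\Lambda$, the only terminal rectangle is $R$, and \eqref{eq:sums} gives the claim. Otherwise every terminal rectangle has size at least $\Lambda$. The claim then follows from \eqref{eq:F}, since $\Phi\ge2\int_0^mG$ and $K=O(m_0)$.
\end{proof}

For the lower bound, principal outcomes suffice.

\begin{proposition}\label{prop:lower}
Let $n_1:=\lceil p^{-3}\rceil$. The closure of $A\cap[1,2n_1]^2$ contains $[1,n_1]^2$ with probability at least $\exp(-2F(p)-Cp^{-1/8}L^4)$.
\end{proposition}

\begin{proof}
Let $S_0$ be a square of side $m_0$. It is contained in $A$ with probability $p^{m_0^2}\ge\exp(-p^{-1/8})$. Starting from $(S_0,\emptyset,1)$, perform rounds until an outcome is exceptional, or $\psi^-\le0$, or $m\ge\Lambda$. This takes a bounded number of rounds for each $p$, and pairs of opposite sides do not occur.

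By Proposition \ref{prop:step}, the quantity $\max(\psi^-,0)e^\Omega$, set to zero after an exceptional outcome, is a submartingale. Its initial value is at least $\exp(-C\sqrt{m_0})$. Its final value vanishes unless $\psi^->0$ and $\Lambda\le m\le\Lambda+O(1)$. In that case \eqref{eq:central} gives $\delta^2|G'|=O(L^2M^{1/4})$ with $M\asymp p^{-1/20}$. By \eqref{eq:F}, the final value is then at most $\exp(2F(p)+Cp^{-1/8}L^4)$. This case therefore has probability at least $\exp(-2F(p)-Cp^{-1/8}L^4)$.

When it occurs and $S_0\subset A$, the final rectangle $S$ is the closure of $A\cap S$, by \eqref{eq:grow}. Its sides lie between $n_0:=\lfloor\Lambda-1/s\rfloor$ and $2\Lambda$. There are at most $p^{-C}$ possibilities for $S$. So, after enlarging $C$, some fixed rectangle of this kind is infected by its own sites with at least the same probability. Translate it to have its lower left site at $(1,1)$.

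Suppose in addition that $A$ meets $[n+1,n+k]\times[1,n]$ and its reflection in the diagonal for every $n_0\le n<n_1$. By \eqref{eq:grow}, the infection then spreads from $[1,n_0]^2$ to $[1,n_1]^2$. By Harris's inequality, this requirement costs a factor no smaller than
\[\prod_{n\ge n_0}\big(1-e^{-ksn}\big)^2\ge\exp\big(-Cp^{-1/20}\big).\qedhere\]
\end{proof}

It remains to count the possible positions of a droplet.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $C_k$ be large. Suppose that $\log N\le F(p)-r(p)$ and that the origin is in the closure of $A\cap[-kN,kN]^2$. Then it lies in the hull of a cluster in this box. By Lemma \ref{lem:seed}, either that hull has size less than $\Lambda$, or the box contains a cluster whose hull has size in $[\Lambda,(k+1)\Lambda]$. By Lemma \ref{lem:crude} and Proposition \ref{prop:upper}, the first event has probability at most
\[\sum_{m\in\frac12\Z,\ 1\le m\le c/p}Cm^3\left(\frac{ekpm}2\right)^{2m/k}+p^{-C}e^{-c'/p}=o(1).\]
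The second has probability at most $N^2p^{-C}\exp(-2F(p)+Cp^{-1/8}L^4)=o(1)$. Thus $\mathcal P(N,p)\to0$. Since infection travels less than distance $k$ per step, also $\P(\tau\le N)\to0$.

Now let $\log N\ge F(p)+r(p)/2$. Write $A$ as the union of independent random sets $A_1$ and $A_2$ with densities $p'$ and $p^2$, where $p'=p+O(p^2)$. Then $F(p')=F(p)+O(1)$. Apply Proposition \ref{prop:lower} to $A_1$ in disjoint cells of side $2n_1$ inside $[0,N)^2$, where $n_1=n_1(p')$. With probability tending to $1$, a square of side $n_1$ in some cell is infected within $4n_1^2$ steps.

Extend this square to $[0,N)^2$ by adding columns and rows alternately. Some added line misses $A_2$ with probability at most $2\sum_{n\ge n_1}(1-p^2)^n=o(1)$. By \eqref{eq:grow}, $\mathcal P(N,p)\to1$.

For the infection time, take $N=\lceil e^{F(p)+r(p)/2}\rceil$. With probability tending to $1$, every horizontal or vertical segment of $n_1$ sites in $[0,N)^2$ meets $A$. An infected square of side $n_1$ then infects each of its unit translates in the box within $n_1$ steps. Hence $\tau\le4n_1^2+2Nn_1\le e^{F(p)+r(p)}$.

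Finally, the statements about $\mathcal P(N,p)$ give $\log N=F(p_c)+O(r(p_c))$. Inverting this relation yields the expansion of $p_c(N)$.
\end{proof}

\end{document}
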